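\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\allowdisplaybreaks

\begin{document}

\title[Strong unique continuation in step three]{On the strong unique continuation property for the sub-Laplacians of the Engel and Cartan groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a harmonic function on a connected open subset of the Engel group, or of the Cartan group, cannot have a zero of infinite order unless it vanishes identically. Such functions need not be real analytic. This answers the question of Garofalo and Rotz on strong unique continuation and on the boundedness of Almgren's frequency for the Carnot groups of step three with two generators.

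\vspace{0.5em}
Sur un ouvert connexe du groupe d'Engel ou du groupe de Cartan, une fonction harmonique non nulle n'a pas de z\'ero d'ordre infini, bien qu'elle ne soit pas analytique en g\'en\'eral.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the zeros of infinite order of solutions to sums of squares of vector fields. Let $X_1,X_2$ be smooth real vector fields on a connected manifold $M$, and put
\begin{equation}\label{OpP}
P=X_1^2+X_2^2 .
\end{equation}
We make two assumptions:
\begin{itemize}
\item[(H)] $X_1,X_2$ and their commutators span the tangent space at every point;
\item[(N)] all the commutators of length four vanish identically.
\end{itemize}
By H\"ormander's theorem \cite{H67}, the solutions of $Pu=0$ are smooth. The main examples are the sub-Laplacians of the two Carnot groups of step three with two generators: the Engel group, of dimension four, and the Cartan group, of dimension five.

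\begin{definition}
A smooth function is flat at a point if it vanishes there with all its derivatives. The operator $P$ has the strong unique continuation property if every solution of $Pu=0$ on a connected open set which is flat at one point is identically zero.
\end{definition}

Bony \cite{Bony} proved that solutions of H\"ormander sums of squares with analytic coefficients are determined by their restriction to an open set. Bahouri \cite{Bah} showed that a smooth potential can destroy this property, which is a serious obstacle to the use of Carleman estimates. Strong unique continuation holds for the Baouendi--Grushin operators, see \cite{G93} and, for recent developments, \cite{BG}. On Carnot groups it was obtained by Garofalo and Lanconelli \cite{GL} and by Garofalo and Rotz \cite{GR} for solutions satisfying an additional condition on their so-called discrepancy. It also holds on the M\'etivier groups, where harmonic functions are analytic. In \cite{GR} it is asked whether every sub-Laplacian of a Carnot group has the property, and whether the Almgren frequency of a harmonic function is locally bounded; see also \cite{G23}. As far as we know, no group of step three was known to have either property. Our result is the following.

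\begin{theorem}\label{Main}
Let $P$ be as in \eqref{OpP} and assume {\rm(H)} and {\rm(N)}. Then $P$ has the strong unique continuation property.
\end{theorem}

\begin{corollary}\label{Cor}
{\rm a)} Under the same assumptions, the zero set of a non-trivial solution on a connected open set lies in a countable union of smooth hypersurfaces. In particular it has measure zero.

{\rm b)} Let $P$ be the sub-Laplacian of the Engel or of the Cartan group, and let $\mathscr B_r$ be the Carnot--Carath\'eodory balls centered at the identity. For every $L$ there is $C_L$ such that, if $u\in L^2(\mathscr B_3)$, $Pu=0$ and $\|u\|_{L^2(\mathscr B_3)}\le L\|u\|_{L^2(\mathscr B_1)}$, then
\[
\|u\|_{L^2(\mathscr B_{2r})}\le C_L\|u\|_{L^2(\mathscr B_r)},\qquad 0<r\le1 .
\]
\end{corollary}

\begin{remark}
We comment on the scope of these statements.
\begin{itemize}
\item[i)] By \cite{GR}, the doubling inequality in {\rm b)} is equivalent to the local boundedness of the frequency.
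\item[ii)] Theorem \ref{Main} applies also to $\partial_x^2+(\partial_y+x^2\partial_t)^2$. This operator and the two sub-Laplacians all have solutions which are not analytic, see \cite{PR}, \cite{He}, \cite{Ch}.
\item[iii)] We do not decide the question of \cite{GR} for groups with more generators or of higher step. The proof uses the fact that $P$ reduces to an ordinary differential operator depending on a single parameter.
\end{itemize}
\end{remark}

We describe the proof. Let $\Delta_t$ be the Laplacian of the center of the Cartan group. Solutions are Gevrey of order three, so they behave like analytic vectors for the non-local operator $(-\Delta_t)^{1/3}$. After adding a variable, the iterates of this operator become the Taylor coefficients of an analytic function. For differential operators this is a classical device, see \cite{BCM} and \cite{CD}. The difficulty is that flatness says nothing about the iterates of a non-local operator. We overcome it by approximating them, on solutions of $Pu=0$, with bi-invariant differential operators. This amounts to an interpolation problem at the non-linear eigenvalues $\alpha$ of $-\partial_\xi^2+(\xi^2-\alpha)^2$, the same numbers that produce the non-analytic solutions. The problem is solvable because no two of them have the same cube.

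\section{Background on the Cartan group and estimates for the quartic oscillator}

\noindent\textbf{The Cartan Group.}
Let $\mathfrak g$ be the free nilpotent Lie algebra of step three generated by $X_1,X_2$. It has the basis
\[
X_1,\quad X_2,\quad Z=[X_1,X_2],\quad T_1=[X_1,Z],\quad T_2=[X_2,Z].
\]
We view these as left-invariant vector fields on the simply connected group $G$, whose identity is denoted by $o$. Unless stated otherwise, $P$ is the operator \eqref{OpP} on $G$. We write $|g|$ for a homogeneous norm and $\pi:G\to\mathbb R^2$ for the projection on the first layer. The center $\{\exp(t_1T_1+t_2T_2)\}$ is identified with $\mathbb R^2_t$. We shall use the bi-invariant operators
\[
A=-\tfrac14\left(Z^2+2X_1T_2-2X_2T_1\right),\qquad B=-\tfrac14\left(T_1^2+T_2^2\right).
\]

For $\omega\in S^1$ put $X=\omega_1X_1+\omega_2X_2$ and $Y=-\omega_2X_1+\omega_1X_2$, and define $T,T'$ from $T_1,T_2$ in the same way. This rotation is an automorphism which preserves $P$, $A$ and $B$. In the coordinates
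\[
g=\exp(pT+p'T')\exp(zZ)\exp(yY)\exp(xX)
\]
we have $|\pi(g)|^2=x^2+y^2$, $X=\partial_x$, $T=\partial_p$, $T'=\partial_{p'}$ and
\[
Y=\partial_y+x\partial_z+\tfrac{x^2}{2}\partial_p+xy\,\partial_{p'},\qquad Z=\partial_z+x\partial_p+y\partial_{p'} .
\]
For $\lambda>0$ define
\[
\mathscr F_\omega v(x;\eta,\zeta,\lambda)=\int e^{-i(y\eta+z\zeta+p\lambda)}\,v\;dp\,dp'\,dy\,dz ,
\]
and introduce $\rho>0$, $\xi$ and $\alpha$ by
\begin{equation}\label{vars}
\lambda=2\rho^3,\qquad \zeta=2\rho^2\xi,\qquad \eta=\rho(\xi^2-\alpha).
\end{equation}
Then $\mathscr F_\omega$ transforms $P$ into $\partial_x^2-q(x)^2$, where
\begin{equation}\label{qx}
q(x)=\eta+x\zeta+\tfrac{x^2}2\lambda=\rho\left((\xi+\rho x)^2-\alpha\right).
\end{equation}
It transforms $A$ and $B$ into the multiplications by
\begin{equation}\label{AB}
\tfrac14(\zeta^2-2\eta\lambda)=\rho^4\alpha\qquad\text{and}\qquad\tfrac14\lambda^2=\rho^6 .
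\end{equation}

\medskip
\noindent\textbf{Analytic and Gevrey Regularity.}
We denote by $WF_A$ the analytic wave front set. The following known results will be used.
\begin{itemize}
\item[(R1)] Solutions of $Pu=0$ belong to the Gevrey class $G^3$ (\cite{DZ}, \cite{ABC}; see also \cite[Theorem 1]{CD}).
\item[(R2)] If a differential operator with analytic coefficients annihilates $u$, its principal symbol vanishes on $WF_A(u)$ (\cite[Theorem 8.6.1]{HBook}).
\item[(R3)] If $Pu=0$, every covector in $WF_A(u)$ annihilates $X_1$, $X_2$ and $Z$. Indeed, where the symbol of $Z$ is not zero the characteristic manifold is symplectic, and there a sum of squares is microlocally analytic hypoelliptic (\cite{Tr}, \cite{Ta}; in microlocal form \cite{Me}, \cite{Sj}).
\item[(R4)] If a smooth function $u$ is flat at all points of a real analytic submanifold $S$, and $WF_A(u)$ does not meet the conormal bundle of $S$, then $u=0$ near $S$ (Boman \cite{Bo}).
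\item[(R5)] $P$ has a unique fundamental solution $\mathscr E$ homogeneous of degree $-8$. It is smooth off $o$, $\mathscr E(g^{-1})=\mathscr E(g)$, and $v=(Pv)*\mathscr E$ for $v\in C_0^\infty(G)$ (Folland \cite{Fo}).
\end{itemize}

\begin{proposition}\label{Ean}
$\mathscr E$ is analytic near every point $g\neq o$ with $\pi(g)=0$.
\end{proposition}

\begin{proof}
Write $g=\exp(zZ+t_1T_1+t_2T_2)$ and suppose that $(g,\sigma)\in WF_A(\mathscr E)$. By (R3), the vector $\tau=(\sigma(T_1),\sigma(T_2))$ is not zero. By its symmetry, $\mathscr E$ is annihilated near $g$ by the right-invariant sub-Laplacian too. At $g$ the right-invariant generators are $X_j+zT_j$, so (R2) gives $z\tau=0$. Hence $z=0$ and $t\neq0$.

Now $\mathscr E$ is homogeneous and, by uniqueness, invariant under the rotations. At $g$ the generators of the dilations and of the rotations are $3(t_1T_1+t_2T_2)$ and $t_1T_2-t_2T_1$. By (R2) both are annihilated by $\sigma$. Thus $\tau=0$, a contradiction.
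\end{proof}

\medskip
\noindent\textbf{The Quartic Oscillator.}
By \cite[Theorem 6.1]{Si}, the equation $\varphi''=(\xi^2-\alpha)^2\varphi$ has a solution $\varphi(\xi,\alpha)$, entire in both variables, such that
\begin{equation}\label{Sib}
\varphi\sim\xi^{-1}e^{-\xi^3/3+\alpha\xi},\qquad \varphi'\sim-\xi\,e^{-\xi^3/3+\alpha\xi}
\end{equation}
as $\xi\to\infty$ in closed subsectors of $|\arg\xi|<\pi/2$. Put
\[
D(\alpha)=-\varphi(0,\alpha)\varphi'(0,\alpha).
\]
If $D(\alpha)\neq0$, the Green function of $-\partial_\xi^2+(\xi^2-\alpha)^2$ on $\mathbb R$ is
\begin{equation}\label{Green}
R_\alpha(\xi,\xi')=\frac{\varphi(\max(\xi,\xi'),\alpha)\,\varphi(-\min(\xi,\xi'),\alpha)}{2D(\alpha)} .
\end{equation}
The zeros of $D$ are the non-linear eigenvalues studied in \cite{PR} and \cite{Ch}. The next lemma rests on standard tools, Gronwall's inequality and a rotation of the variable. We prove it because the exact constants in the exponents are needed. We write
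\[
\alpha=a+ib,\qquad a_+=\max(a,0),\qquad \Lambda=2+|\alpha|+|\xi|+|\xi'|,
\]
with $\xi'=0$ when this variable does not occur.

\begin{lemma}\label{ODE}
{\rm i)} For $\alpha\in\mathbb C$ and $\xi\in\mathbb R$,
\[
|\varphi(\xi,\alpha)|+|\varphi'(\xi,\alpha)|\le C\Lambda^C\exp\Big(\tfrac43a_+^{3/2}-\int_0^\xi|s^2-a|\,ds\Big).
\]
{\rm ii)} If $\alpha=\kappa e^{i\theta}$ with $\kappa\in\mathbb R$ and $|\theta|\le\pi/3$, then
\[
|D(\alpha)|\ge\exp\big(\tfrac83\kappa_+^{3/2}\cos\tfrac{3\theta}2\big)\ge1 .
\]
\end{lemma}

\begin{proof}
i) Let $V=\xi^2-\alpha$ and $\xi_0=2(1+|\alpha|)^{1/2}$. On $[\xi_0,\infty)$ we have $\Re V\ge\frac34\xi^2$, and $\int_{\xi_0}^\infty|V^{-1/2}(V^{-1/2})''|\,d\xi$ is bounded uniformly in $\alpha$. The Liouville--Green theorem \cite[Chapter 6, Theorem 11.1]{Ol} gives there
\[
|\varphi|+|\varphi'|\le C\xi\,e^{-\xi^3/3+a\xi}.
\]
This is the claim for $\xi\ge\xi_0$, because
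\begin{equation}\label{area}
\int_0^\xi|s^2-a|\,ds=\frac{\xi^3}3-a\xi+\frac43a_+^{3/2}\qquad\text{for }\xi\ge\sqrt{a_+}.
\end{equation}
For $\xi\le\xi_0$ put $m=(1+|V|^2)^{1/2}$ and $E=|\varphi'|^2+m^2|\varphi|^2$. From $V^2+m^2=2V\,\Re V+1$ and $2|\varphi\varphi'|\le E/m$ we get
\[
|E'|\le\big(2|\xi^2-a|+m^{-1}+|(\log m^2)'|\big)E .
\]
The integral of $m^{-1}$ over $\mathbb R$ is uniformly bounded, since $m\ge1$ and $m\ge(|\xi|-\sqrt{a_+})^2$. The function $m$ has at most four intervals of monotonicity, so the variation of $\log m^2$ on $[\xi,\xi_0]$ is at most $C\log\Lambda$. Gronwall's inequality, started at $\xi_0$, completes the proof.

ii) Let $\psi(s)=\varphi(e^{i\theta/2}s,\alpha)$ for $s\ge0$, and $\mu=e^{3i\theta/2}$. Then $\Re\mu\ge0$ and $\psi''=\mu^2(s^2-\kappa)^2\psi$. The function $F=-\Re(\bar\mu\psi'\bar\psi)$ satisfies
\[
-F'=\Re\mu\,\big(|\psi'|^2+(s^2-\kappa)^2|\psi|^2\big)\ge2\Re\mu\,|s^2-\kappa|\,F .
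\]
Hence $F(s)\exp\big(2\Re\mu\int_0^s|\sigma^2-\kappa|\,d\sigma\big)$ is non-increasing. By \eqref{Sib}, $F(s)\sim\exp(-2\Re\mu\,(s^3/3-\kappa s))$ as $s\to\infty$. So, by \eqref{area}, the non-increasing function tends to $\exp(\frac83\kappa_+^{3/2}\Re\mu)$. It remains to note that $|D(\alpha)|\ge F(0)$.
\end{proof}

Part i) gives $|D(\alpha)|\le Ce^{C|\alpha|^{3/2}}$. For $a>0$, Taylor's formula gives $a^{3/2}-\Re\alpha^{3/2}\le\frac38b^2a^{-1/2}$. Inserting the lemma in \eqref{Green} we therefore obtain
\begin{equation}\label{Rest}
|R_\alpha(\xi,\xi')|\le C\Lambda^C\exp\Big(b^2|a|^{-1/2}-\Big|\int_\xi^{\xi'}|s^2-a|\,ds\Big|\Big),\qquad|b|\le|a|,
\end{equation}
where $b^2|a|^{-1/2}$ is read as $0$ at $\alpha=0$.

\medskip
\noindent\textbf{Interpolation at the Non-linear Eigenvalues.}
On the zeros of $D$, the functions $\alpha^{-1}$ and $\alpha^{-2}$ can be expressed in terms of $\alpha^3$. We need this in a quantitative form.

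\begin{lemma}\label{Interp}
There is $C_0\geq1$ with the following property. For $r\ge1$ and $j\in\{0,1,2\}$ there is a polynomial $h$ such that $Q(\alpha)=1-\alpha^jh(\alpha^3)$ has degree at most $C_0r^{3/2}$, the quotient $Q/D$ is holomorphic in $|\alpha|<4r$, and
\[
|Q(\alpha)|+|Q(\alpha)/D(\alpha)|\le e^{C_0r^{3/2}},\qquad|\alpha|\le2r .
\]
\end{lemma}

\begin{proof}
The product $\widetilde D(w)$ of the values of $D$ at the three cube roots of $w$ is an entire function, and $|\widetilde D(w)|\le Ce^{C|w|^{1/2}}$. The cube roots of a real number lie in the closed double sector of Lemma \ref{ODE} ii). Hence $|\widetilde D|\ge1$ on $\mathbb R$.

Let $\ell=(4r)^3$ and let $w_1,\dots,w_J$ be the zeros of $\widetilde D$ in $|w|\le\ell$, counted with multiplicity. Jensen's formula gives $J\le Cr^{3/2}$. Put
\[
\Pi(w)=\prod_{i=1}^J\frac{w-w_i}{\ell}.
\]
On $|w|=2\ell$ we have $|\Pi|\ge1$. The maximum principle gives $|\widetilde D/\Pi|\le e^{Cr^{3/2}}$ inside this circle, and so $|\Pi|\ge e^{-Cr^{3/2}}$ on $[-2\ell,2\ell]$.

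By Lemma \ref{ODE} ii), the zeros of $D$ lie in the two sectors $\pi/3<|\arg\alpha|<2\pi/3$. The map $\alpha\mapsto\alpha^3$ sends their union biholomorphically onto $\mathbb C\setminus\mathbb R$; let $\beta$ be its inverse. Let $\mathscr C$ be the sum of the oriented boundaries of the half-discs $\{|w|<2\ell,\ \pm\Im w>0\}$. We define $h$ by Hermite's formula
\[
h(w)=\frac1{2\pi i}\int_{\mathscr C}\beta(\sigma)^{-j}\,\frac{\Pi(\sigma)-\Pi(w)}{(\sigma-w)\,\Pi(\sigma)}\,d\sigma ,
\]
taking on each boundary the limits of $\beta$ from the inside. The singularity at $\sigma=0$ is integrable, and $h$ is a polynomial of degree less than $J$. For $|w|=3\ell$ we have $|\Pi(w)|\le4^J$, so the lower bounds for $\Pi$ give $|h(w)|\le e^{Cr^{3/2}}$. The same then holds for $|w|\le3\ell$.

In the two half-discs, Cauchy's formula shows that $\beta^{-j}-h$ is the product of $\Pi$ and a holomorphic function. Consequently $Q$ vanishes at each zero of $D$ in $|\alpha|<4r$, to at least the same order.

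Finally, choose $N\le Cr^{3/2}$ such that $|Q|,|D|\le e^N$ on $|\alpha|=3r$. On that circle the subharmonic function $\log|Q/D|$ is bounded by $N-\log|D|$. The latter function is non-negative, and its mean is at most $N-\log|D(0)|\le N$. The Poisson kernel is at most $5$ for $|\alpha|\le2r$, so $\log|Q/D|\le5N$ there.
\end{proof}

\medskip
\noindent\textbf{Adding a Variable.}
On $\mathbb R^2_t$ let $\Theta=(-\Delta_t/4)^{1/3}$. This is the Fourier multiplier $\rho^2$, where $\rho=(|\tau|/2)^{1/3}$.

\begin{lemma}\label{AddVar}
For every $C_1>0$ there is $r_0>0$ with the following property. Let $f\in G^3(\mathbb R^2)$ have compact support and be flat at $0$. Assume that, for some $K$,
\[
|\Theta^nf(0)|\le KC_1^nn^{2n/3},\qquad n\ge1 .
\]
Then $f$ has mean zero on every circle $|t|=r$ with $r<r_0$.
\end{lemma}

\begin{proof}
In this proof $K$ may increase from line to line, while $C_2,C_3,C_4$ depend only on $C_1$. We have $|\hat f(\tau)|\le Ke^{-c_f\rho}$ for some $c_f>0$. Hence
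\[
U(s)=(2\pi)^{-2}\int\cos(s\rho)\hat f(\tau)\,d\tau
\]
is bounded and real analytic on $\mathbb R$. Its Taylor series at $0$ is $\sum u_ns^{2n}$, where
\[
|u_n|=\frac{|\Theta^nf(0)|}{(2n)!}\le K(C_2n^{-4/3})^n .
\]
This series converges everywhere, so it represents $U$ on all of $\mathbb R$. We claim that
\begin{equation}\label{rem}
\Big|U(s)-\sum_{n<N}u_ns^{2n}\Big|\le K\big(C_3N^{-4/3}s^2\big)^N,\qquad s\in\mathbb R,\ N\ge1 .
\end{equation}
Put $\sigma=C_2N^{-4/3}s^2$. If $\sigma\le1/2$, the tail of the series is at most $2K\sigma^N$. If $\sigma\ge1/2$, then $|U(s)|\le K(2\sigma)^N$ and, for $n<N$,
\[
|u_n|s^{2n}\le K\sigma^n(N/n)^{4n/3}\le K2^{-n}(2e\sigma)^N .
\]
This proves \eqref{rem}.

We can write $e^{-\rho^6}=\int_{\mathbb R}k(s)\cos(s\rho)\,ds$, where $|k(s)|\le Ce^{-c|s|^{6/5}}$; the bound follows by shifting the contour in the Fourier integral for $k$. In particular $\int s^{2N}|k(s)|\,ds\le C^NN^{5N/3}$. Let $m(\sigma)$ be the mean of $f$ on the circle $|t|^2=\sigma$. By the formula for the heat kernel of $\mathbb R^2$,
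\[
H(\varepsilon):=\int_{\mathbb R}k(s)U(\varepsilon s)\,ds=\varepsilon^{-6}\int_0^\infty e^{-\sigma/\varepsilon^6}m(\sigma)\,d\sigma .
\]
By \eqref{rem}, $H(\varepsilon)$ differs from a polynomial of degree less than $2N$ by at most $K(C_4\varepsilon^2N^{1/3})^N$. Since $f$ is flat at $0$, $H(\varepsilon)$ tends to zero faster than any power of $\varepsilon$, so this polynomial is zero. Taking for $N$ the integer part of $(eC_4\varepsilon^2)^{-3}$ we get, for small $\varepsilon$,
\[
|H(\varepsilon)|\le Ke^{-r_0^2/\varepsilon^6},\qquad r_0^2=(eC_4)^{-3}.
\]
A compactly supported function whose Laplace transform decays at this rate vanishes on $[0,r_0^2)$.
\end{proof}

\section{Proof of Theorem \ref{Main}}

We work first on $G$. Fix a neighborhood $\Omega$ of $o$ and a function $\chi\in G^3\cap C_0^\infty(\Omega)$ equal to one near $o$. Let $\mathscr N$ be the space of the solutions of $Pu=0$ in $\Omega$ which are flat at $o$. The main estimate is the following.

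\begin{proposition}\label{Key}
There is $C_1$, depending only on $\chi$, with the following property. If $u\in\mathscr N$ and $f$ is the restriction of $\chi u$ to the center, then, for some $K$,
\[
|\Theta^nf(0)|\le KC_1^nn^{2n/3},\qquad n\ge1 .
\]
\end{proposition}

\begin{proof}
The constants $C,c,\delta$ depend only on $\chi$. The constant $K$ may depend on $u$, but not on $n$ or $\omega$. It is enough to consider large $n$.

Put $v=\chi u$. Then $Pv$ is supported in $\operatorname{supp}d\chi$, a compact set which does not contain $o$. By Proposition \ref{Ean} and compactness there is $\delta>0$ such that $\mathscr E$ is analytic near $g^{-1}$ whenever $g\in\operatorname{supp}d\chi$ and $|\pi(g)|\le4\delta$. With a fixed smooth cut-off function we write $Pv=\nu_0+\nu_1$, where
\[
|\pi|\le4\delta\ \text{ on }\operatorname{supp}\nu_0,\qquad|\pi|\ge3\delta\ \text{ on }\operatorname{supp}\nu_1 .
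\]
Then $v=v_0+v_1$ with $v_i=\nu_i*\mathscr E$. The function $v_0$ has a bounded holomorphic extension to a complex neighborhood of $o$ which is independent of $u$. If $W$ is a left-invariant differential operator homogeneous of degree $d$, then
\begin{equation}\label{decay}
Wv_i(g)=O\big((1+|g|)^{-8-d}\big).
\end{equation}
On the center $|g|^{-8}$ is comparable to $|t|^{-8/3}$. So the restrictions $f_i$ of $v_i$ to the center are integrable with all their derivatives.

We apply Lemma \ref{Interp} with
\[
r=\big(n/(4C_0)\big)^{2/3},\qquad j\equiv-n\pmod3 .
\]
By Cauchy's inequalities,
\begin{equation}\label{coef}
Q(\alpha)=1-\sum_{\substack{0\le k\le n/4\\ k\equiv j\ (\mathrm{mod}\ 3)}}c_k\alpha^k,\qquad|c_k|\le C^nr^{-k}.
\end{equation}
For these $k$ the number $(n-2k)/3$ is a positive integer. Therefore
\[
S_n=\sum_kc_kA^kB^{(n-2k)/3}
\]
is a differential operator. By \eqref{AB}, $\mathscr F_\omega$ transforms it into the multiplication by $\rho^{2n}(1-Q(\alpha))$. Since $v$ is flat at $o$, we have $S_nv(o)=0$. Hence $\Theta^nf(0)=I_1+I_2+I_3$, where
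\[
I_1=\Theta^nf_0(0),\qquad I_2=-S_nv_0(o),\qquad I_3=\Theta^nf_1(0)-S_nv_1(o).
\]

\medskip
\noindent\textbf{Estimate of the term $I_1$.}
The function $f_0$ is bounded, and it is analytic on a fixed disc around $0$. Let $\psi_n$ be Ehrenpreis cut-off functions supported in that disc and equal to one on a fixed smaller disc, with $|\partial^\gamma\psi_n|\le(Cn)^{|\gamma|}$ for $|\gamma|\le n$; see \cite[Theorem 1.4.2]{HBook}. Then
\[
|\widehat{\psi_nf_0}(\tau)|\le KC^n(1+|\tau|/n)^{-n}.
\]
Integration against $|\tau|^{2n/3}$ gives $|\Theta^n(\psi_nf_0)(0)|\le KC^nn^{2n/3}$.

Away from the origin the kernel of $(-\Delta_t)^\sigma$ has modulus
\[
\pi^{-2}\,4^\sigma\,\Gamma(1+\sigma)^2\,|\sin\pi\sigma|\;|t|^{-2-2\sigma}.
\]
With $\sigma=n/3$ this gives the same bound for $\Theta^n((1-\psi_n)f_0)(0)$. Thus $|I_1|\le KC^nn^{2n/3}$.

\medskip
\noindent\textbf{Estimate of the term $I_2$.}
The operator $A^kB^{(n-2k)/3}$ is a linear combination of products of $N=(2n+2k)/3$ fields of the basis, and the moduli of the coefficients have sum at most $C^n$. By Cauchy's inequalities on $N$ nested polydiscs, each product applied to $v_0$ is bounded at $o$ by $K(CN)^N$. By \eqref{coef} and the choice of $r$,
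\begin{equation}\label{I2}
|I_2|\le KC^n\sum_{k\le n/4}r^{-k}\,n^{(2n+2k)/3}\le KC^nn^{2n/3}.
\end{equation}

\medskip
\noindent\textbf{Estimate of the term $I_3$.}
Fix $\omega$ and $\lambda>0$. Integrating by parts in $p$ and using \eqref{decay}, we see that $\int e^{-ip\lambda}v_1\,dp\,dp'$ is a Schwartz function of $(x,y,z)$. Its value at the origin is $\hat f_1(\lambda\omega)$, so
\[
\hat f_1(\lambda\omega)=(2\pi)^{-2}\iint\mathscr F_\omega v_1(0;\eta,\zeta,\lambda)\,d\eta\,d\zeta .
\]
The same holds with $S_nv_1$ in place of $v_1$. The equation $Pv_1=\nu_1$ and \eqref{qx} give
\[
\mathscr F_\omega v_1(0;\eta,\zeta,\lambda)=-\rho^{-1}\int R_\alpha(\xi,\xi+\rho x)\,\mathscr F_\omega\nu_1(x;\eta,\zeta,\lambda)\,dx .
\]
By Fourier inversion in polar coordinates, $I_3=-(2\pi)^{-4}\int_{S^1}J_\omega(\nu_1)\,d\omega$, where
\[
J_\omega(\mu)=\int_0^\infty\Big(\iiint\rho^{2n-1}Q(\alpha)R_\alpha(\xi,\xi+\rho x)\,\mathscr F_\omega\mu\;d\eta\,d\zeta\,dx\Big)\lambda\,d\lambda .
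\]
On the support of $\nu_1$ we have $x^2+y^2\ge9\delta^2$. Using a partition of unity in $y$ we write $\nu_1=\mu_0+\mu_++\mu_-$, where
\[
|x|\ge\delta\ \text{ on }\operatorname{supp}\mu_0,\qquad\pm y\ge\delta\ \text{ on }\operatorname{supp}\mu_\pm .
\]
As $\omega$ varies, these functions stay in a bounded subset of $C_0^\infty$.

\smallskip
\emph{The contribution of $\mu_0$.} Put $\vartheta=(\eta,\zeta,\lambda)$. All norms on quadratic polynomials are equivalent, so for $|x|\ge\delta$
\[
\Big|\int_\xi^{\xi+\rho x}|s^2-\alpha|\,ds\Big|=\Big|\int_0^x|q(x')|\,dx'\Big|\ge c|\vartheta| .
\]
Here $\alpha$ is real, and \eqref{Rest} gives $|R_\alpha|\le C\Lambda^Ce^{-c|\vartheta|}$. By \eqref{vars} and \eqref{AB},
\[
\rho^3\le|\vartheta|,\qquad\rho^4|\alpha|\le|\vartheta|^2,\qquad\Lambda\le C\rho^{-4}(1+|\vartheta|)^2 .
\]
For $k\le n/4$ write $\rho^{2n}\alpha^k=\rho^{2n-4k}(\rho^4\alpha)^k$. Since $2n-4k\ge n$ and $n$ is large, the first factor absorbs all the negative powers of $\rho$. We obtain
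\[
|J_\omega(\mu_0)|\le KC^n\sum_{k\le n/4}r^{-k}\int(1+|\vartheta|)^{(2n+2k)/3+C}e^{-c|\vartheta|}\,d\vartheta .
\]
As in \eqref{I2}, this is at most $KC^nn^{2n/3}$.

\smallskip
\emph{The contribution of $\mu_+$.} For fixed $x,\zeta,\lambda$ we take $\alpha$ as integration variable instead of $\eta$. We move the path from the real axis to the curve
\[
\alpha=a+ib(a),\qquad b(a)=r\max(1,|a|/r)^{1/4},\qquad a\in\mathbb R .
\]
We claim that in the region $0\le b\le b(a)$ the function $QR_\alpha$ is holomorphic and
\begin{equation}\label{QR}
|Q(\alpha)R_\alpha(\xi,\xi')|\le C^n\Lambda^C\,(b(a)/r)^n .
\end{equation}
If $|a|\le r$, then $|\alpha|\le2r$, and the claim follows from \eqref{Green}, Lemma \ref{ODE} i) and the properties of $Q/D$ in Lemma \ref{Interp}. If $|a|\ge r$, then $b\le|a|$, so $D(\alpha)\neq0$. Moreover $b^2|a|^{-1/2}\le r^{3/2}\le n$, and \eqref{coef} gives $|Q(\alpha)|\le C^n(|a|/r)^{n/4}$. So the claim follows from \eqref{Rest}.

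The function $\mathscr F_\omega\mu_+$ is entire in $\eta$, and $\Im\eta=-\rho b$. Since $y\ge\delta$ on the support of $\mu_+$, for every $N$ we have
\[
|\mathscr F_\omega\mu_+|\le K_N(1+|\eta|+|\zeta|)^{-N}e^{-\delta\rho b},\qquad b\ge0 .
\]
Together with \eqref{QR}, this justifies the change of path. We also have
\[
\Lambda\le C(1+|\alpha|)(1+|\zeta|)(\rho+\rho^{-2}).
\]
So a value of $N$ independent of $n$ makes the integral in $\zeta$ converge. Fixed powers of $r$ are bounded by $C^n$, and we find
\begin{multline*}
|J_\omega(\mu_+)|\le KC^n\int_{\mathbb R}\Big(1+\frac{|a|}r\Big)^C\Big(\frac{b(a)}r\Big)^n\\
\times\int_0^\infty(\rho^C+\rho^{-C})\,\rho^{2n}e^{-\delta\rho b(a)}\,d\rho\,da .
\end{multline*}
The inner integral is at most $C^nn^{2n}b(a)^{C-2n}$. Since $r$ is a fixed multiple of $n^{2/3}$,
\[
|J_\omega(\mu_+)|\le KC^nn^{2n}r^{-2n}\int_{\mathbb R}\Big(1+\frac{|a|}r\Big)^{C-n/4}da\le KC^nn^{2n/3}.
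\]

The term $\mu_-$ is treated in the same way, with the complex conjugate path. Hence $|I_3|\le KC^nn^{2n/3}$, and the proposition is proved.
\end{proof}

We now deduce the theorem.

\medskip
\noindent\textbf{Step one}: every $u\in\mathscr N$ is flat on a disc of the center.

Let $r_0$ be given by Lemma \ref{AddVar} for the constant $C_1$ of Proposition \ref{Key}. We decrease it so that $\chi=1$ on the central disc $S=\{|t|<r_0\}$. Then every element of $\mathscr N$ has mean zero on the circles $|t|=r<r_0$. Since $\mathscr N$ is invariant under $T_1$ and $T_2$, the restriction $f=u|_S$ has the following property: all the derivatives $\partial^\gamma f$ have mean zero on all these circles.

We use a classical argument on spherical means, see \cite[Chapter VI]{CH}. The divergence theorem gives
\[
\int_{|t|=r}t_i\,\partial^\gamma f=r\int_{|t|<r}\partial_i\partial^\gamma f=0 .
\]
By the Leibniz formula, $t_if$ then has the same property as $f$. By induction $f$ is orthogonal to all polynomials on each circle, so $f=0$.

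Thus all the elements of $\mathscr N$ vanish on $S$. The right-invariant differential operators preserve $\mathscr N$, and the right-invariant fields span every tangent space. Hence $u$ is flat at each point of $S$.

\medskip
\noindent\textbf{Step two}: every $u\in\mathscr N$ vanishes near $o$.

A covector conormal to $S$ annihilates $T_1$ and $T_2$. By (R3), a covector in $WF_A(u)$ annihilates $X_1$, $X_2$ and $Z$. No non-zero covector does both, so (R4) applies.

\medskip
\noindent\textbf{Step three}: passage to $M$.

Let $X_1,X_2$ satisfy (H) and (N), and let $u$ be a solution on a connected open subset of $M$ which is flat at $x_0$. By (N), the Lie algebra generated by the two fields is a quotient of $\mathfrak g$. The corresponding local action of $G$ gives a smooth map $\Phi$ from a neighborhood of $o$ to $M$, with $\Phi(o)=x_0$, which sends the two left-invariant generators to the given fields. By (H), $\Phi$ is a submersion.

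The function $u\circ\Phi$ solves the equation on $G$ near $o$ and is flat at $o$. By Step two it vanishes near $o$, and so $u$ vanishes near $x_0$. Therefore the set of the points where $u$ is flat is open. It is also closed and not empty, so $u\equiv0$. Theorem \ref{Main} is proved.

\begin{proof}[Proof of Corollary \ref{Cor}]
a) By Theorem \ref{Main}, at each zero of $u$ some derivative $w$ of $\Re u$ or $\Im u$, possibly of order zero, satisfies $w=0$ and $dw\neq0$. In a coordinate patch the sets $\{w=0,\ dw\neq0\}$ form a countable family of smooth hypersurfaces.

b) By hypoellipticity, the solutions with $\|u\|_{L^2(\mathscr B_1)}=1$ and $\|u\|_{L^2(\mathscr B_3)}\le L$ form a compact subset of $C^\infty(\mathscr B_3)$. None of them is flat at the identity. Hence there is $k$ such that their Taylor polynomials $u_k$ of weighted degree $k$ stay away from zero. If $\delta_r$ are the dilations, we get, uniformly in $u$,
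\[
\|u_k\circ\delta_r\|_{L^2(\mathscr B_1)}\ge cr^k,\qquad\|(u-u_k)\circ\delta_r\|_{L^2(\mathscr B_2)}\le Cr^{k+1}.
\]
The norms of $L^2(\mathscr B_1)$ and $L^2(\mathscr B_2)$ are equivalent on polynomials of weighted degree at most $k$. This gives the doubling inequality for $r\le r_1$, where $r_1$ depends only on $L$. It also gives a lower bound for $\|u\|_{L^2(\mathscr B_{r_1})}$, which settles the case $r_1\le r\le1$.
\end{proof}

\end{document}
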